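\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Unbounded Sobolev norms for the Hirota--Satsuma and Gear--Grimshaw systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that generic smooth solutions of the Hirota--Satsuma system on the line are unbounded in $H^{1/2}$ whenever the dispersion ratio exceeds one and the conserved mass is definite. These solutions are global and bounded in $L^2$. For the original system with definite mass, we find exactly the ratios for which all smooth solutions stay bounded in $H^1$. We also treat the Hamiltonian Gear--Grimshaw system with ratio $1/4$. Its solutions are bounded in $H^1$, and we show that generic smooth ones are unbounded in $H^s$ for $s\geq s_*=1.135\ldots$. The proofs rest on a cascade of resonant three-wave interactions in which every step is triggered by an arbitrarily small wave and is almost complete.
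\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and literature review}

This paper concerns the long-time behavior of real-valued solutions of the Hirota--Satsuma system
\begin{equation}\label{HS}\tag{H-S}
\left\{\begin{aligned}
u_t+au_{xxx}&=\beta\partial_x(u^2)+\gamma\partial_x(v^2),\\
v_t+v_{xxx}&=\theta uv_x,
\end{aligned}\right.\qquad (t,x)\in\R\times\R,
\end{equation}
with real coefficients and $a\gamma\theta\neq0$. It models two interacting long waves, and $a$ is the ratio of their dispersions. The mass
\begin{equation}\label{mass}
M=\int(\theta u^2-2\gamma v^2)\,dx
\end{equation}
is conserved. The original system of \cite{HS} has $\beta=a\theta$, and then so is the energy
\begin{equation}\label{energy}
E=\int (1-a)\theta\Big(u_x^2+\frac23\theta u^3\Big)-2\gamma\big(3v_x^2+\theta uv^2\big)\,dx .
\end{equation}

Write $\HH^s=H^s(\R)\times H^s(\R)$, and let $\HH^\infty=\bigcap_s\HH^s$ with its Fr\'echet topology. The Cauchy problem in $\HH^s$ was studied by Feng \cite{Feng}, Alvarez-Samaniego and Carvajal \cite{AC}, and Yang and Zhang \cite{YZ}. Deiga \cite{Deiga} then allowed different regularities for the two components. For $a>1/4$, $a\neq1$ and $\gamma\theta<0$, he proved global well-posedness in $H^k\times H^s$ throughout the region
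\begin{equation}\label{region}
\mathscr A=\{(k,s):\ k\geq0,\ s\geq k/2,\ k-2<s<k+3\}.
\end{equation}
His proof combines \eqref{mass} with persistence of regularity, so the only norm that it bounds uniformly in time is that of $L^2$. We ask whether the stronger norms stay bounded.

The same question arises for the Hamiltonian system
\begin{equation}\label{GG}\tag{G-G}
\left\{\begin{aligned}
u_t+au_{xxx}&=\partial_x\,G_u(u,v),\\
v_t+v_{xxx}&=\partial_x\,G_v(u,v),
\end{aligned}\right.\qquad G=g_0u^3+g_1u^2v+g_2uv^2+g_3v^3,
\end{equation}
with $a>0$ and $g_j\in\R$. This is the diagonal form, without first-order terms, of the Gear--Grimshaw model for internal waves \cite{GG}. It conserves $\int u^2+v^2$ and $\int\frac a2u_x^2+\frac12v_x^2+G$. Hence its smooth solutions are global and bounded in $\HH^1$ (see \cite{BPST,YZ}).

Growth of a Sobolev norm that lies above the coercive conservation laws means that energy is moving to high frequencies. Polynomial upper bounds for such norms go back to Bourgain \cite{B96} and Staffilani \cite{Staffilani}. Bourgain \cite{B00} asked whether unbounded trajectories exist. For the cubic Schr\"odinger equation, arbitrarily large finite growth on $\mathbb T^2$ was found in \cite{CKSTT}, and unbounded trajectories on $\R\times\mathbb T^2$ in \cite{HPTV}. Chen \cite{ChenNLS} has recently announced them on $\mathbb T^2$. In one dimension they are known for the cubic Szeg\H o equation \cite{GerardGrellier,GP}, the Calogero--Moser derivative Schr\"odinger equation \cite{GL} and the half-wave equation \cite{ChenT,ChenR}, all of which are nonlocal. We know of no earlier example for \eqref{GG}, or for \eqref{HS} with definite mass.

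\subsection{Main results}

Our first result answers the question for \eqref{HS} when $a>1$.

\begin{theorem}\label{thmHS}
Let $a>1$, $\beta\in\R$ and $\gamma\theta<0$. For a dense $G_\delta$ set of data in $\HH^\infty$, the global solution of \eqref{HS} satisfies
\[
\limsup_{t\to\infty}\|u(t)\|_{H^{1/2}}=\infty
\qquad\text{and}\qquad
\limsup_{t\to\infty}\|v(t)\|_{H^s}=\infty\quad\text{for every }s>\tfrac12 .
\]
\end{theorem}

In this range the energy \eqref{energy} is indefinite. The second result shows that a coupled KdV system can have unbounded trajectories even when it is Hamiltonian and its mass and energy control the $\HH^1$ norm. Set
\begin{equation}\label{sstar}
\sigma=\frac{\sqrt5-1}{2},\qquad s_*=\frac{\log(1/\sigma)}{2\log(2\sigma)}=1.135\ldots
\end{equation}

\begin{theorem}\label{thmGG}
Let $a=1/4$ and $g_1g_2\neq0$. For a dense $G_\delta$ set of data in $\HH^\infty$, the global solution of \eqref{GG} satisfies
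\[
\sup_{t}\|(u,v)(t)\|_{\HH^1}<\infty
\qquad\text{and}\qquad
\limsup_{t\to\infty}\|u(t)\|_{H^{s_*}}=\infty .
\]
\end{theorem}

In both theorems the data can be taken arbitrarily small in any given Sobolev norm. The method also covers the other cases with $a>1/4$ in which \eqref{mass} or \eqref{energy} fails to be coercive.

\begin{theorem}\label{thmOther}
Let $\beta\in\R$. Assume either that
\begin{enumerate}
\item $a=1$ and $s>0$, or that
\item $a>1/4$, $a\neq1$, $\gamma\theta>0$ and $s=0$.
\end{enumerate}
Then the data in $\HH^\infty$ for which the solution of \eqref{HS} exists on $[0,\infty)$ and is bounded there in $\HH^s$ form a meagre set.
\end{theorem}

If $\beta=a\theta$, $a<1$ and $\gamma\theta<0$, then \eqref{mass}, \eqref{energy} and the Gagliardo--Nirenberg inequality bound the $\HH^1$ norm for all time. Theorems \ref{thmHS} and \ref{thmOther} therefore give a dichotomy for the original system.

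\begin{corollary}
Let $\beta=a\theta$, and assume that $\gamma\theta<0$ or that $a>1/4$. If $a<1$ and $\gamma\theta<0$, every solution of \eqref{HS} with data in $\HH^\infty$ is global and bounded in $\HH^1$. Otherwise, only a meagre set of data has this property.
\end{corollary}

Finally, in the off-diagonal spaces of \cite{Deiga} we obtain a polynomial rate. It holds even when both conservation laws are coercive.

\begin{theorem}\label{thmRate}
Let $a>1/4$, $a\neq1$, $\gamma\theta<0$, and let $(k,s)\in\mathscr A$ with $k>s$. For a dense $G_\delta$ set of data in $H^k\times H^s$, the solution of \eqref{HS} satisfies
\[
\limsup_{t\to\infty}\,t^{-\alpha}\|u(t)\|_{H^k}=\infty\qquad\text{for every }\alpha<\frac{k-s}{2s}.
\]
\end{theorem}

\begin{remark}
Theorems \ref{thmHS} and \ref{thmGG} give growth along a sequence of times, with no rate. Their proofs use perturbations that are widely spread in space, so they say nothing about Schwartz data. Theorem \ref{thmOther} does not decide between blow-up in finite and in infinite time. For \eqref{GG}, we leave open the range $1<s<s_*$ and the ratios $a\notin\{1/4,4\}$; the ratio $4$ reduces to $1/4$ by exchanging $u$ and $v$.
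\end{remark}

\subsection{Overview of the method}

Consider wave packets of amplitude $\epsilon$ and length $1/\epsilon$. For times of order $1/\epsilon$, their envelopes solve a semilinear hyperbolic system that retains only the resonant interactions. This is the regime of resonant geometric optics (cf.\ \cite{JMR}). Suppose that the envelope system amplifies a Sobolev norm by an arbitrarily large factor. Placing many distant copies of such a solution next to a given one produces arbitrarily large growth near any datum, and Baire's theorem turns this into generic unboundedness. The passage from instability to unbounded orbits is due to Hani \cite{Hani}; see also \cite{GerardGrellier}. Chen \cite{ChenR} combined it with replicated packets for the half-wave equation on the line.

The main task is thus to build the amplification. In a resonant triad, a \emph{pump} $C$ can decay into two waves $A$ and $B$. For \eqref{HS} with $a>1$, the wave $B$ has a higher frequency than $C$ and is the pump of the next triad. For \eqref{GG}, the frequency of $B$ is only $\sigma$ times that of $C$. However, when $a=1/4$, the wave $B$ resonates with its own second harmonic and turns into it. The harmonic is the next pump, and $2\sigma>1$.

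To make the decay almost complete, we send a \emph{seed} $A$ of area $\pi/2$, in suitable units, through a long and weak pump. The area does not constrain the $L^2$ norm, so the seed can be as small as we like. Near the seed the dynamics reduces to the sine-Gordon equation, and almost all of the pump emerges as $B$. This mechanism is known in physics from the $\pi$-pulse regime of Raman amplifiers \cite{MSF}. See \cite{KRB} for three-wave interactions in general and \cite{ABDP} for second harmonic generation. In order to iterate it, we must also prove that the outgoing wave is again long and weak, and that it separates from what is left of the other waves. We do this with local conservation laws and an energy identity for derivatives along the characteristics of the seed.

Section \ref{secPre} reduces the problem to the envelope system. Section \ref{secCascade} proves the conversion result and iterates it. Section \ref{secProofs} identifies the resonances of \eqref{HS} and \eqref{GG} and proves the theorems.

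\medskip
\noindent\textit{Further notation.} We write $\bu=(u_1,u_2)=(u,v)$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. The norm of $L^2(\R)$ is $\|\cdot\|$. Since $C$ denotes a wave, constants are written as $K$ or absorbed in $\lesssim$.

\section{Preliminaries}\label{secPre}

For $a>0$, both systems have the form
\begin{equation}\label{gen}
\partial_tu_j+a_j\partial_x^3u_j=Q_j(\bu,\bu_x):=\sum_{l,m=1}^2\mathfrak q_{jlm}\,u_l\,\partial_xu_m,\qquad j=1,2,
\end{equation}
with $a_1=a$, $a_2=1$ and real constants $\mathfrak q_{jlm}$. By \cite[Theorem 1.2]{YZ}, every such system is locally well-posed in $\HH^r$ for $r\geq1$, on a time interval that depends only on the norm of the data. As usual, the contraction argument also propagates higher regularity. Thus each datum in $\HH^\infty$ has a maximal solution in $C^1([0,T^*);\HH^\infty)$, and $T^*<\infty$ only if the $\HH^1$ norm is unbounded. We call these solutions \emph{smooth}.

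We need a stability estimate on the time scale $1/\epsilon$. The system need not be symmetric, so we recover the lost derivative from Kato's smoothing effect \cite{Kato}. The weight is built from the solution, in the spirit of \cite{HO}.

\begin{lemma}\label{stab}
Let $r\geq3$ be an integer and $L\geq1$. There is $K\geq2$ with the following property. Let $0<\epsilon\leq1$, $0<\delta\leq\epsilon/K$ and $t_0\leq L/\epsilon$. Let $\tilde\bu\in C^1([0,t_0];\HH^\infty)$, put $F_j=\partial_t\tilde u_j+a_j\partial_x^3\tilde u_j-Q_j(\tilde\bu,\tilde\bu_x)$, and assume that
\[
\|\tilde\bu\|_{W^{r+1,\infty}}\leq L\epsilon,\qquad\|\tilde\bu\|^2\leq L\epsilon,\qquad\|(F_1,F_2)\|_{\HH^r}\leq\epsilon\delta\qquad\text{on }[0,t_0].
\]
Then every smooth solution with $\|\bu(0)-\tilde\bu(0)\|_{\HH^r}\leq\delta$ exists on $[0,t_0]$ and satisfies $\|\bu-\tilde\bu\|_{\HH^r}\leq K\delta$ there.
\end{lemma}

\begin{proof}
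The difference $\bw=\bu-\tilde\bu$ solves
\[
\partial_tw_j+a_j\partial_x^3w_j=Q_j(\bu,\bw_x)+Q_j(\bw,\tilde\bu_x)-F_j .
\]
We work on a time interval on which $\|\bw\|_{\HH^r}\leq\epsilon$, so that $\|\bu\|_{W^{2,\infty}}+\|\bu\|^2\lesssim\epsilon$. Define
\[
\phi(t,x)=1+\frac1\epsilon\int_{-\infty}^x|\bu(t,x')|^2\,dx' .
\]
Then $1\leq\phi\lesssim1$, $|\phi_{xxx}|\lesssim\epsilon$, and
\[
\epsilon\phi_t=\sum_ja_j\big((\partial_xu_j)^2-2u_j\partial_x^2u_j\big)+2\sum_j\int_{-\infty}^xu_jQ_j(\bu,\bu_x)=O(\epsilon^2).
\]
Let $\ff=\partial_x^p\bw$ with $0\leq p\leq r$. By the Leibniz rule, the splitting $\bu=\tilde\bu+\bw$ and Sobolev embedding,
\[
\|\partial_tf_j+a_j\partial_x^3f_j-Q_j(\bu,\ff_x)\|\lesssim\epsilon(\|\bw\|_{\HH^r}+\delta).
\]
Since $-2\int\phi ff_{xxx}=\int\phi_{xxx}f^2-3\int\phi_xf_x^2$, we obtain
\[
\frac d{dt}\int\phi|\ff|^2\leq-\frac{3\min_ja_j}{\epsilon}\int|\bu|^2|\ff_x|^2+K_0\int|\bu||\ff_x||\ff|+K_0\epsilon\big(\|\bw\|_{\HH^r}^2+\delta^2\big).
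\]
By Young's inequality, the sum of the first two terms on the right is at most a constant times $\epsilon\|\ff\|^2$. Summing over $p$ and applying Gronwall's inequality gives $\|\bw\|_{\HH^r}\leq K\delta/2\leq\epsilon/2$ for a suitable $K$. A continuity argument completes the proof.
\end{proof}

The case $\epsilon=1$ shows that smooth solutions depend continuously on their data in $\HH^\infty$ on compact time intervals. It also allows us to superpose distant solutions.

\begin{lemma}\label{super}
Let $\bu^0,\dots,\bu^p$ be smooth solutions on $[0,t_0]$. For large $d$, the solution $\bu^{(d)}$ with datum $\sum_l\bu^l(0,\cdot-ld)$ exists on $[0,t_0]$. Moreover, for $s\geq0$ and $j=1,2$,
\[
\lim_{d\to\infty}\|u_j^{(d)}(t_0)\|_{H^s}^2=\sum_{l=0}^p\|u_j^l(t_0)\|_{H^s}^2 .
\]
\end{lemma}

\begin{proof}
Let $\tilde\bu=\sum_l\bu^l(t,\cdot-ld)$ and $r\geq\max\{3,s\}$. The error $F_j$ is a sum of products of translates whose mutual distance tends to infinity. The trajectories are compact in $\HH^{r+1}$, so $F_j\to0$ in $C([0,t_0];H^r)$. Now apply Lemma \ref{stab} with $\epsilon=1$, and note that the translates are asymptotically orthogonal in $H^s$.
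\end{proof}

\begin{definition}
A \textbf{resonant solution} on $[0,T]$ is a family of functions $Z_{j,\xi}\in C_c^\infty([0,T]\times\R;\mathbb C)$, indexed by $j\in\{1,2\}$ and $\xi\in\R$, with the following properties. Only finitely many are nonzero, $Z_{j,-\xi}=\overline{Z_{j,\xi}}$, and for every $(j,\xi)$,
\begin{equation}\label{res}
(\partial_t-3a_j\xi^2\partial_x)Z_{j,\xi}=\sum i\xi''\,\mathfrak q_{jlm}\,Z_{l,\xi'}Z_{m,\xi''}.
\end{equation}
The sum runs over all $(l,\xi')$ and $(m,\xi'')$ such that $\xi'+\xi''=\xi$ and
\begin{equation}\label{phase}
\Phi:=-a_j\xi^3+a_l\xi'^3+a_m\xi''^3
\end{equation}
vanishes. We write $|Z_j(t)|_s^2=\sum_\xi\langle\xi\rangle^{2s}\|Z_{j,\xi}(t)\|^2$ and $|Z|_s^2=|Z_1|_s^2+|Z_2|_s^2$.
\end{definition}

\begin{lemma}\label{wkb}
Let $Z$ be a resonant solution on $[0,T]$, and set
\[
z_j^\epsilon(t,x)=\epsilon\sum_\xi Z_{j,\xi}(\epsilon t,\epsilon x)\,e^{i(\xi x+a_j\xi^3t)} .
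\]
For small $\epsilon>0$, the smooth solution $\bw^\epsilon$ with $w_j^\epsilon(0)=z_j^\epsilon(0)$ exists on $[0,T/\epsilon]$. For $s\geq0$ and $0\leq t\leq T$,
\[
\lim_{\epsilon\to0}\epsilon^{-1/2}\|w_j^\epsilon(t/\epsilon)\|_{H^s}=|Z_j(t)|_s .
\]
The same holds for the $\dot H^s$ norm with $s>0$, if $\langle\xi\rangle$ is replaced by $|\xi|$.
\end{lemma}

\begin{proof}
For each pair $(l,\xi')$, $(m,\xi'')$ for which \eqref{phase}, with $\xi=\xi'+\xi''$, does not vanish, add to $z_j^\epsilon$ the corrector
\[
\epsilon^2\,\frac{\xi''\mathfrak q_{jlm}}{\Phi}\,(Z_{l,\xi'}Z_{m,\xi''})(\epsilon t,\epsilon x)\,e^{i(\xi x+(a_l\xi'^3+a_m\xi''^3)t)} .
\]
The result $\tilde u_j$ is real. When it is inserted in \eqref{gen}, the resonant terms of order $\epsilon^2$ cancel by \eqref{res}, and the others cancel against the correctors. The error and all of its derivatives are therefore $O(\epsilon^3)$, and they are supported in $|x|\lesssim1/\epsilon$. Hence, in any $H^r$, the error is $O(\epsilon^{5/2})$ and the correctors are $O(\epsilon^{3/2})$. Lemma \ref{stab} with $\delta\sim\epsilon^{3/2}$ gives $\|w_j^\epsilon-z_j^\epsilon\|_{H^r}\lesssim\epsilon^{3/2}$ on $[0,T/\epsilon]$. The Fourier transforms of the terms of $z_j^\epsilon$ concentrate at the distinct points $\xi$, so the limits follow from Plancherel's theorem.
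\end{proof}

\begin{proposition}[From amplification to unboundedness]\label{baire}
Fix $j\in\{1,2\}$ and $s\geq0$. Suppose that for all $r,K\geq1$ there is a resonant solution, on some interval $[0,T]$, with
\begin{equation}\label{amp}
|Z_j(T)|_s>K\,|Z(0)|_r .
\end{equation}
Then the data in $\HH^\infty$ for which $T^*=\infty$ and $\sup_{t\geq0}\|u_j(t)\|_{H^s}<\infty$ form a meagre set. If all smooth solutions are global, its complement is a dense $G_\delta$ set.
\end{proposition}

\begin{proof}
Let $\mathscr F_m$ be the set of data with $T^*=\infty$ and $\sup_{t\geq0}\|u_j(t)\|_{H^s}\leq m$. Take a solution $\bu$ with $\bu(0)\in\mathscr F_m$, and let $r\geq1$ and $\delta>0$. By \eqref{amp} and Lemma \ref{wkb}, there is a smooth solution $\bw$ on some interval $[0,t_0]$ with
\[
0<\|\bw(0)\|_{\HH^r}\leq\delta,\qquad\|w_j(t_0)\|_{H^s}>\frac m\delta\|\bw(0)\|_{\HH^r}.
\]
Choose $p\in\mathbb N$ with $\delta^2\leq p\|\bw(0)\|_{\HH^r}^2\leq2\delta^2$, and apply Lemma \ref{super} to $\bu$ and $p$ copies of $\bw$. For large $d$ we get
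\[
\|\bu^{(d)}(0)-\bu(0)\|_{\HH^r}\leq2\delta,\qquad\|u_j^{(d)}(t_0)\|_{H^s}>m .
\]
By continuous dependence, $\bu^{(d)}(0)$ lies outside the closure of $\mathscr F_m$. Thus no point of $\mathscr F_m$ is interior to that closure, and $\mathscr F_m$ is nowhere dense. If all smooth solutions are global, then $\mathscr F_m$ is also closed, and Baire's theorem gives the last assertion.
\end{proof}

\section{The resonant cascade}\label{secCascade}

In this section we study the hyperbolic systems to which \eqref{res} will be reduced. We first record their basic properties, then analyze a single step, and finally iterate.

\subsection{Chains of triads}

The unknowns are real functions of $(t,y)$. Each unknown $F$ has a constant velocity $c(F)$, and we write $DF=F_t+c(F)F_y$. Let $\lambda_j,\kappa_j>0$. A \emph{chain of type I} and length $n$ has unknowns $C_0,\dots,C_n$ and $A_0,\dots,A_{n-1}$, and reads
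\begin{equation}\label{I}
DA_j=\lambda_jC_jC_{j+1},\qquad DC_j=\lambda_{j-1}A_{j-1}C_{j-1}-\lambda_jA_jC_{j+1}.
\end{equation}
A \emph{chain of type II} has the further unknowns $B_0,\dots,B_{n-1}$, and reads
\begin{equation}\label{II}
DA_j=\lambda_jB_jC_j,\qquad DB_j=\lambda_jA_jC_j-\kappa_jB_jC_{j+1},\qquad DC_j=\kappa_{j-1}B_{j-1}^2-\lambda_jA_jB_j .
\end{equation}
Terms with an index out of range are omitted. We require that
\begin{equation}\label{vel}
\begin{aligned}
&c(A_j)<\min\{c(C_j),c(C_{j+1})\}\ \text{ and }\ c(C_j)\neq c(C_{j+1})&&\text{for type I},\\
&c(A_j)<c(C_j)<c(C_{j+1})=c(B_j)&&\text{for type II}.
\end{aligned}
\end{equation}

For type I, put $R_j=|C_j|$ and $h_j=2\lambda_jA_jC_jC_{j+1}$. For type II, put $R_j=(B_{j-1}^2+C_j^2)^{1/2}$ and $h_j=2\lambda_jA_jB_jC_j$. In both cases, with $c(R_j)=c(C_j)$,
\begin{equation}\label{MR}
D(A_j^2)=h_j,\qquad D(R_j^2)=h_{j-1}-h_j,\qquad|h_j|\leq2\lambda_j|A_j|R_jR_{j+1}.
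\end{equation}
Hence the Manley--Rowe quantities
\begin{equation}\label{cons}
\sum_l\|R_l\|^2\qquad\text{and}\qquad\|A_j\|^2-\sum_{l>j}\|R_l\|^2
\end{equation}
are conserved. Together they bound the $L^2$ norm of every unknown.

\begin{lemma}\label{chainwp}
Every chain is globally well-posed in $H^1$, and data in $C_c^\infty$ give smooth solutions with compact support on bounded time intervals. Suppose that a sequence of $H^1$ data is bounded in $L^2\cap L^\infty$ and converges in $L^2_\loc$ to an $H^1$ datum. Then the corresponding solutions converge in $L^2_\loc$ at each time.
\end{lemma}

\begin{proof}
Local well-posedness in the algebra $H^1$ is standard. So are the finite speed of propagation and the persistence of regularity while the solution stays bounded. We prove an $L^\infty$ bound.

For $F$ among the $A_j$ and $R_j$, let $F^*(y)=\sup_{0\leq t\leq\tau}|F(t,y+c(F)t)|$. By \eqref{MR} and \eqref{vel}, $F^*(y)$ is at most $|F(0,y)|$ plus a linear combination of integrals
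\[
\int_0^\tau F_1^*(y+\alpha_1t)\,F_2^*(y+\alpha_2t)\,dt,
\]
where $F_1,F_2$ belong to the same list and $\alpha_1,\alpha_2$ are distinct and nonzero. By Cauchy--Schwarz in $t$, such an integral is $\lesssim\|F_1^*\|\|F_2^*\|$ in $L^\infty$ and $\lesssim\tau^{1/2}\|F_1^*\|\|F_2^*\|$ in $L^2$. A continuity argument now bounds every $F^*$ in $L^2$, and then in $L^\infty$, for a time $\tau$ that depends only on the $L^2$ norm of the data. By \eqref{cons} we can iterate. Thus the solution is bounded on $[0,T]\times\R$ in terms of $T$ and the $L^2\cap L^\infty$ norm of its data.

The last assertion follows from this bound and Gronwall's inequality for $\int e^{-|y|}|\Delta|^2dy$, where $\Delta$ is the difference of two solutions.
\end{proof}

\subsection{Almost complete conversion}

In the frame of $A_0$, and after rescaling time, a chain of length one becomes
\begin{equation}\label{step}
\left\{\begin{aligned}
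A_t&=BC,& B_t+b_2B_y&=AC-\kappa BS,\\
C_t+b_1C_y&=-AB,\qquad& S_t+b_2S_y&=\kappa B^2 .
\end{aligned}\right.
\end{equation}
Here $b_1,b_2>0$ are distinct. For type I we have $\kappa=0$, $S=0$ and $C_1=B$. For type II we have $\kappa>0$, $C_1=S$ and $b_1<b_2$.

For $\mu>0$ and $y_0\in\R$, we define the class of long and weak pumps
\[
\mathscr P(\mu,y_0)=\{P\in H^1(\R):\ \|P\|\leq1,\ \|P'\|\leq\mu,\ P=0\text{ on }[y_0,\infty)\}.
\]
Its elements satisfy $\|P\|_{L^\infty}^2\leq\mu$.

\begin{proposition}[Conversion]\label{conv}
For every $\delta\in(0,1)$ there exist $\ell,\mu>0$ and a seed $A^0\in C_c^\infty((0,\ell))$ with $\|A^0\|\leq\delta$ such that the following holds. Let $P\in\mathscr P(\mu,0)$, and solve \eqref{step} with $(A,B,C,S)(0)=(A^0,0,P,0)$. Then:
\begin{enumerate}
\item The solution is bounded on $[0,\infty)\times\R$, and $B=S=0$ for $y\geq\ell+b_2t$.
\item There are $P^+\in\mathscr P(\delta,\ell)$ with $\|P^+\|^2\geq\|P\|^2-\delta$, and times $t_k\to\infty$, such that
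\[
(A,B,C,S)(t_k,\cdot+b_2t_k)\longrightarrow
\begin{cases}(0,P^+,0,0),&\kappa=0,\\ (0,0,0,P^+),&\kappa>0,\end{cases}
\qquad\text{in }L^2_\loc .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $b=\sqrt{b_1b_2}$. Taking $\ell$ large, we can fix $A^0\in C_c^\infty((0,\ell))$ with
\[
\frac1b\int A^0\,dy=\frac\pi2,\qquad\|A^0\|\leq\delta .
\]
Let $\nu=c_0\delta^2$, where $c_0\in(0,1)$ is small and depends only on $b_1,b_2$. We will choose a distance $Y\geq\ell$ and then $\mu\leq\nu$. Until the end of Step 4 we assume that $P\in C_c^\infty((-\infty,0))$.

\medskip
\noindent\textit{Step 1: Conservation laws.} With $R^2=B^2+S^2$, we have
\begin{align}
(C^2+R^2)_t+(b_1C^2+b_2R^2)_y&=0,\label{law1}\\
(C^2+A^2)_t+(b_1C^2)_y&=0.\label{law2}
\end{align}
We also have $(A^2+R^2)_t+b_2(R^2)_y\leq2|C|(A^2+R^2)$. Integrating this over $y<0$ and over $y>\ell+b_2t$, and using Gronwall's inequality, we find that
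\begin{equation}\label{supp}
A=B=S=0\quad\text{unless }0<y<\ell+b_2t .
\end{equation}
In particular $C=P(y-b_1t)$ for $y\leq0$. By \eqref{law1},
\begin{equation}\label{flux}
\|C(t)\|^2+\|R(t)\|^2\leq1,\qquad\int_0^\infty(b_1C^2+b_2R^2)(t,y)\,dt\leq1\quad\text{for every }y .
\end{equation}
Since $A_t=BC$, it follows that $|A|\leq\|A^0\|_{L^\infty}+1/b$. Note also that $S\geq0$.

Next, let
\[
e=C_t^2+B_t^2+\tfrac12S_t^2,\qquad J=b_1C_t^2+b_2B_t^2+\tfrac12b_2S_t^2 .
\]
Differentiate \eqref{step} in $t$ and substitute $A_t=BC$. In $e_t+J_y$ the terms $AB_tC_t$ cancel, and so do the terms $\kappa BB_tS_t$. This leaves
\begin{equation}\label{en}
e_t+J_y=2BC(CB_t-BC_t)-2\kappa SB_t^2\leq2BC(CB_t-BC_t).
\end{equation}

\medskip
\noindent\textit{Step 2: The sine-Gordon front.} Let $\Psi_0(y)=b^{-1}\int_0^yA^0$. Picard iteration gives a unique smooth solution on $\tau,y\geq0$ of
\begin{equation}\label{sg}
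\Psi(\tau,y)=\Psi_0(y)+\int_0^y\!\!\int_0^\tau\sin\Psi\cos\Psi\,d\tau'\,dy' .
\end{equation}
It satisfies $(\Psi_\tau^2)_y+(\cos^2\Psi)_\tau=0$ and $|\Psi_\tau(\tau,\ell)|\leq\ell$. By the choice of the area, $\cos\Psi(0,y)=0$ for $y\geq\ell$. Integrating over $[0,\tau]\times[\ell,y]$ and letting $y\to\infty$, we get
\[
\int_\ell^\infty\cos^2\Psi(\tau,y)\,dy\leq\tau\ell^2 .
\]
By Fubini's theorem, we can therefore fix $Y\geq\ell$, independent of $P$, such that
\begin{equation}\label{Y}
b^2\int_0^{1/b^2}\cos^2\Psi(\tau,Y)\,d\tau\leq\frac\nu2 .
\end{equation}

\medskip
\noindent\textit{Step 3: The layer $0\leq y\leq Y+1$.} In this step the constants may depend on the coefficients, on $A^0$ and on $Y$, but not on $P$, $\mu$ or time.

Along their respective characteristics, $|DC|\leq|A|R$ and $|DR|\leq|A||C|$. Followed backward, these characteristics reach either $y=0$, where $|C|\leq\mu^{1/2}$ and $R=0$, or $t=0$, where $C=R=0$. Since $A$ is bounded, Gronwall's inequality in $y$ for $\sup_{0\le t\leq T}(|C|+R)$, with $T$ arbitrary, yields
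\begin{equation}\label{layer}
C^2+R^2\lesssim\mu\qquad\text{for }t\geq0,\ y\leq Y+1 .
\end{equation}

Let $f(y)=\int_0^TJ(t,y)\,dt$. We have $f(0)\leq b_1^2\mu^2$, and $e(0,y)=0$ for $y\geq0$. By \eqref{en}, \eqref{layer} and \eqref{flux},
\[
f(y)\lesssim\mu^2+\mu\int_0^yf^{1/2}\lesssim\mu^2+\int_0^yf .
\]
Thus $f\lesssim\mu^2$ in the layer, uniformly in $T$.

Now set $\zeta=\sqrt{b_1}\,C+i\sqrt{b_2}\,B$ and $\psi(t,y)=b^{-1}\int_0^yA(t,y')\,dy'$. By \eqref{step},
\[
\zeta_y-i\psi_y\zeta=-b_1^{-1/2}C_t-ib_2^{-1/2}(B_t+\kappa BS).
\]
The right side is $O(\mu^{1/2})$ in $L^2_t(0,\infty)$, by the bound on $f$ together with \eqref{layer} and \eqref{flux}. Hence
\begin{equation}\label{rot}
\|\zeta(\cdot,y)-\zeta_0\,e^{i\psi(\cdot,y)}\|_{L^2_t}\lesssim\mu^{1/2},\qquad\text{where }\zeta_0(t)=\sqrt{b_1}\,P(-b_1t).
\end{equation}
Note that $\int_0^\infty\zeta_0^2=\|P\|^2$, so $\tau(t):=b^{-2}\int_0^t\zeta_0^2$ takes values in $[0,1/b^2]$. From $\psi_{ty}=b^{-2}\operatorname{Re}\zeta\operatorname{Im}\zeta$ and \eqref{rot},
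\[
\psi(t,y)=\Psi_0(y)+\int_0^y\!\!\int_0^t\dot\tau\,\sin\psi\cos\psi\,dt'\,dy'+O(\mu^{1/2}).
\]
By \eqref{sg}, the function $\Psi(\tau(t),y)$ solves the same equation without the error. Gronwall's inequality in $y$ gives $\sup_t|\psi(t,y)-\Psi(\tau(t),y)|\lesssim\mu^{1/2}$. We insert this in \eqref{rot} at $y=Y$ and use \eqref{Y}. If $\mu$ is small enough, then for every $T>0$,
\begin{equation}\label{out}
\int_0^Tb_1C^2(t,Y)\,dt\leq\nu,\qquad\int_0^Tb_2B^2(t,Y)\,dt\geq\int_0^T\zeta_0^2\,dt-\nu .
\end{equation}
We fix $\mu$ so that, in addition, \eqref{layer} gives $C^2+R^2\leq\nu$ for $y\leq Y+1$.

\medskip
\noindent\textit{Step 4: Slow variation for all time.} From now on, implicit constants depend only on $b_1$ and $b_2$. We claim that
\begin{equation}\label{slow}
\mathcal E(t):=\int e(t,y)\,dy\lesssim\nu\qquad\text{for all }t\geq0 .
\end{equation}
Put $p=C^2$, $q=B^2$, $h=2ABC$ and $\tilde h=2\kappa SB^2\geq0$. Then
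\[
p_t+b_1p_y=-h,\qquad q_t+b_2q_y=h-\tilde h,\qquad\int_0^t\!\!\int\tilde h=\|S(t)\|^2\leq1 .
\]
The right side of \eqref{en} is $pq_t-qp_t$, and integration by parts gives
\begin{align*}
\int(pq_t-qp_t)&=\int h(p+q)-\tilde hp+(b_1+b_2)qp_y,\\
\frac d{dt}\int\tfrac12(q^2-p^2)&=\int h(p+q)-\tilde hq,\\
\frac d{dt}\int\tfrac12(p+q)^2&=\int(b_2-b_1)qp_y-\tilde h(p+q).
\end{align*}
Let $\omega=(b_1+b_2)/(b_2-b_1)$ and $W=\frac12(q^2-p^2)+\frac\omega2(p+q)^2$. It follows that
\begin{equation}\label{mod}
\frac d{dt}\Big(\mathcal E-\int W\Big)\leq\int\tilde h\,\big(q-p+\omega(p+q)\big).
\end{equation}
At $t=0$ we have $\mathcal E\leq b_1^2\mu^2$ and $\int|W|\lesssim\int P^4\leq\mu$.

We will also use a pointwise bound. By \eqref{law1}, $|(b_1C^2+b_2R^2)_y|\lesssim(C^2+R^2)^{1/2}e^{1/2}$. Hence, on any interval $I$ of length one,
\begin{equation}\label{sup}
\sup_I(C^2+R^2)\lesssim m_I+(m_I\,\mathcal E)^{1/2},\qquad m_I:=\int_I(C^2+R^2)\,dy .
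\end{equation}

\smallskip
\noindent\textbf{Case A:} $b_1>b_2$. Here $\kappa=0$, so $\tilde h=0$. Moreover $\omega<-1$, so $W\leq0$. Thus \eqref{mod} gives $\mathcal E\lesssim\mu\leq\nu$.

\smallskip
\noindent\textbf{Case B:} $b_1<b_2$. Now $W$ has the unfavorable sign, and we must rule out concentration. We show that $m_I\leq2\nu$ for every unit interval $I$ and every time $t_0$. This is known if $I\subset(-\infty,Y+1]$. Otherwise $I\subset(Y,\infty)$. In that case let $I(t)=I-b_2(t_0-t)$, with right endpoint $y(t)$. By \eqref{law1} and \eqref{law2},
\begin{align*}
\frac d{dt}\int_{I(t)}(C^2+R^2)&\leq(b_2-b_1)\,C^2(t,y(t)),\\
\frac d{dt}\int_{y(t)}^\infty(C^2+A^2)&\leq-(b_2-b_1)\,C^2(t,y(t)).
\end{align*}
So the sum of the two integrals is nonincreasing. Let $t_1$ be the first time in $[0,t_0]$ at which $I(t)\subset[Y,\infty)$. Either $t_1=0$ or $I(t_1)=[Y,Y+1]$, so the first integral is at most $\nu$ at time $t_1$. By \eqref{law2} and \eqref{out}, the second is at most
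\[
\int_Y^\infty(C^2+A^2)(t_1)\,dy=\int_0^{t_1}b_1C^2(t,Y)\,dt\leq\nu .
\]
This proves $m_I\leq2\nu$. Now let $\mathcal E^*=\sup_{[0,T]}\mathcal E$. Since $\int(p+q)\leq1$ and $\iint\tilde h\leq1$, the estimates \eqref{mod} and \eqref{sup} give
\[
\mathcal E^*\lesssim\mu+\sup_{[0,T]\times\R}(p+q)\lesssim\nu+(\nu\,\mathcal E^*)^{1/2}.
\]
Hence \eqref{slow} holds in this case too.

\smallskip
In both cases, \eqref{sup} and \eqref{slow} show that $C$ and $R$ are bounded, which proves (1). The estimates \eqref{supp}, \eqref{flux}, \eqref{out} and \eqref{slow}, and the $L^\infty$ bounds, are preserved by convergence in $C([0,T];H^1)$. By density and Lemma \ref{chainwp}, they hold for every $P\in\mathscr P(\mu,0)$.

\medskip
\noindent\textit{Step 5: The outgoing wave.} For $z\in\R$, the laws \eqref{law1} and \eqref{law2} give
\begin{equation}\label{mono}
\frac d{dt}\int_{z+b_2t}^\infty(C^2+R^2)=(b_1-b_2)C^2,\qquad\frac d{dt}\int_{z+b_2t}^\infty(R^2-A^2)=b_2A^2,
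\end{equation}
with the right sides evaluated at $(t,z+b_2t)$. The integrals on the left are bounded. Moreover, $\kappa B^2$ is the derivative of the bounded function $S$ along this line. Therefore
\begin{equation}\label{decay}
\sup_z\int_0^\infty(A^2+C^2+\kappa B^2)(t,z+b_2t)\,dt<\infty .
\end{equation}
Integrating against $e^{-|z|}dz$, we find $t_k\to\infty$ such that $(A,C,\kappa B)(t_k,\cdot+b_2t_k)\to0$ in $L^2_\loc$.

Let $X=B$ if $\kappa=0$, and $X=S$ if $\kappa>0$. Then $X_t+b_2X_y$ equals $AC$ or $\kappa B^2$, respectively. By \eqref{decay}, the limit
\[
P^+(z)=\lim_{t\to\infty}X(t,z+b_2t)
\]
exists for every $z$. It also exists in $L^2_\loc$, because $X$ is bounded. This gives the convergence in (2). Clearly $\|P^+\|\leq1$, and $P^+=0$ on $[\ell,\infty)$.

Along $t_k$, the translates of $X_t+b_2X_y$ tend to zero in $L^1_\loc$, while $\|X_t\|^2\leq2\mathcal E\lesssim\nu$. Hence $P^+\in H^1$ and $\|(P^+)'\|^2\lesssim\nu$. For small $c_0$ this gives $P^+\in\mathscr P(\delta,\ell)$.

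Finally, let $z<0$ and $t_z=(Y-z)/b_2$. By \eqref{law1}, \eqref{law2} and \eqref{out},
\[
\int_Y^\infty(R^2-A^2)(t_z)\,dy=\int_0^{t_z}b_2R^2(t,Y)\,dt\geq\int_0^{t_z}\zeta_0^2\,dt-\nu .
\]
The second integral in \eqref{mono} is nondecreasing in time. Evaluating it at $t_k$ and using \eqref{supp}, we obtain $\int_z^\ell(P^+)^2\geq\int_0^{t_z}\zeta_0^2-\nu$. Letting $z\to-\infty$ gives $\|P^+\|^2\geq\|P\|^2-\nu$.
\end{proof}

\subsection{Iteration along the chain}

\begin{proposition}[Cascade]\label{cascade}
For every chain and every $\delta>0$, there are a time $T$ and a solution with data in $C_c^\infty$ with the following properties. Initially $\|C_0\|=1$, $\|A_j\|\leq\delta$ for all $j$, and the other unknowns vanish. At time $T$,
\[
\|C_n(T)\|^2\geq\tfrac12\qquad\text{and}\qquad\|A_j(T)\|^2\geq\tfrac12\quad\text{for }0\leq j<n .
\]
\end{proposition}

\begin{proof}
We prove the following statement by induction on the length $n$.

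\smallskip
\noindent\textit{Claim.} For every chain and every $\delta\in(0,1)$ there is $\mu>0$ such that, for all $y_0$ and $P\in\mathscr P(\mu,y_0)$, there are $T\geq0$ and seeds $A_j^0\in C_c^\infty$ with $\|A_j^0\|\leq\delta$ and $\operatorname{supp}A_0^0\subset(y_0,\infty)$ for which the following holds. The solution with $C_0(0)=P$, $A_j(0)=A_j^0$ and all other data zero satisfies $\|C_n(T)\|^2\geq\|P\|^2-\delta$.

\smallskip
For $n=0$ take $T=0$. Let $n\geq1$. We may assume that $y_0=0$, $c(A_0)=0$ and $\lambda_0=1$, and we write $b_2=c(C_1)$. Deleting the unknowns of index $0$ leaves a chain of length $n-1$. Let $\mu_1$ be the constant that the Claim assigns to it for the tolerance $\delta/3$.

Apply Proposition \ref{conv} to the first step, with $\min\{\delta/3,\mu_1\}$ in place of $\delta$. This determines $\mu$, $\ell$ and $A_0^0$. Given $P\in\mathscr P(\mu,0)$, it also provides $P^+\in\mathscr P(\mu_1,\ell)$ and times $t_k$. The Claim for the shorter chain, applied to $P^+$, provides a time $T'$ and seeds $\tilde A_1,\dots,\tilde A_{n-1}$ with $\operatorname{supp}\tilde A_1\subset(\ell,\infty)$. These do not depend on $k$.

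We start the full chain from $P$, $A_0^0$ and
\[
A_j^0(y)=\tilde A_j\big(y+(c(A_j)-b_2)t_k\big),\qquad1\leq j<n .
\]
Under free transport, these seeds equal $\tilde A_j(y-b_2t_k)$ at time $t_k$. Since $c(A_1)<b_2$, the first of them is supported in $y>\ell+b_2t$ for $0\leq t\leq t_k$. There $C_1$ vanishes, by Proposition \ref{conv}(1), so $A_1C_1=0$. Consequently, on $[0,t_k]$ the solution of the full chain consists of the solution of \eqref{step}, the freely transported seeds, and zeros.

Now translate the state at time $t_k$ by $b_2t_k$. The resulting sequence is bounded in $L^2\cap L^\infty$. By Proposition \ref{conv}(2), it converges in $L^2_\loc$ to the state with $C_1=P^+$, $A_j=\tilde A_j$ for $j\geq1$, and all other unknowns zero. That state evolves according to the shorter chain. By Lemma \ref{chainwp},
\[
\liminf_{k\to\infty}\|C_n(t_k+T')\|^2\geq\|P^+\|^2-\frac\delta3\geq\|P\|^2-\frac{2\delta}3 .
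\]
Taking $k$ large proves the Claim.

To conclude, we may assume that $\delta\leq1/2$. By dilation there is $P\in\mathscr P(\mu,0)\cap C_c^\infty$ with $\|P\|=1$. The Claim gives the bound for $C_n(T)$, and \eqref{cons} gives $\|A_j(T)\|\geq\|C_n(T)\|$.
\end{proof}

\section{Growth of Sobolev norms}\label{secProofs}

We now embed the chains in the resonant system. Suppose that $a\neq1$. We look for solutions of the form $Z_{j,\xi}=-iz_{j,\xi}$, with $z_{j,\xi}$ real and odd in $\xi$. Then \eqref{res} becomes
\begin{equation}\label{real}
(\partial_t-3a_j\xi^2\partial_x)z_{j,\xi}=\sum\xi''\,\mathfrak q_{jlm}\,z_{l,\xi'}z_{m,\xi''}.
\end{equation}
For $\xi=0$ and $\xi'\neq0$, resonance forces $l=m$. The terms $(\xi',-\xi')$ and $(-\xi',\xi')$ then cancel, so the equations for $\xi=0$ hold automatically. If $j=l=m$, then $\Phi=-3a_j\xi\xi'\xi''$, so three nonzero frequencies of the same component never resonate. Only triads that involve both components remain.

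\subsection{The Hirota--Satsuma system}

Let $a>1/4$ and $a\neq1$. The coupling terms of \eqref{HS} involve one frequency of $u$ and two of $v$. Up to signs, we can write these as $\eta'-\eta\neq0$, $\eta$ and $\eta'$. They resonate exactly when
\begin{equation}\label{quad}
a(\eta'-\eta)^2=\eta'^2+\eta\eta'+\eta^2 .
\end{equation}
This is a quadratic equation for $\eta'/\eta$ with two distinct real roots $\rho$ and $1/\rho$. They are positive if $a>1$ and negative if $1/4<a<1$.

Choose either root $\rho$, and set
\[
\eta_j=\rho^j,\quad V_j=z_{2,\eta_j}\quad(0\leq j\leq n),\qquad\xi_j=\eta_{j+1}-\eta_j,\quad U_j=z_{1,\xi_j}\quad(0\leq j<n).
\]
Up to signs, each frequency of $u$ belongs to exactly one triad. Moreover, $\eta_j$ and $\eta_l$ belong to a common triad only if $|j-l|=1$. So these modes and their conjugates excite no others, and \eqref{real} reduces to
\begin{equation}\label{HSchain}
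DU_j=-2\gamma\xi_jV_jV_{j+1},\qquad DV_j=\theta\eta_{j-1}U_{j-1}V_{j-1}-\theta\eta_{j+1}U_jV_{j+1}.
\end{equation}
By \eqref{quad}, the velocities are $c(V_j)=-3\eta_j^2$ and $c(U_j)=-3(\eta_j^2+\eta_j\eta_{j+1}+\eta_{j+1}^2)$.

If $a>1$, we choose the root for which $\gamma\theta(\rho-1)<0$, and we put
\begin{equation}\label{norm}
\lambda_j=\sqrt{-2\gamma\theta\xi_j},\qquad V_j=\eta_j^{-1/2}C_j,\qquad U_j=\frac{\lambda_j}{\theta\sqrt{\eta_j\eta_{j+1}}}\,A_j .
\end{equation}
Then \eqref{HSchain} becomes \eqref{I} with $y=x$, and \eqref{vel} holds because $\rho>0$. Note that $\|V_j\|^2=\rho^{-j}\|C_j\|^2$ and $\|U_j\|^2\sim\rho^{-j}\|A_j\|^2$.

\begin{proof}[Proof of Theorem \ref{thmHS}]
Here $\rho>1$. Fix $r$. Given $n$, take the solution from Proposition \ref{cascade}. We choose $\delta$ so small that $|Z(0)|_r\leq K_r$, with $K_r$ independent of $n$. At the final time,
\[
|Z_1(T)|_{1/2}^2\gtrsim\sum_{j<n}\xi_j\,\rho^{-j}\gtrsim n,\qquad|Z_2(T)|_s^2\gtrsim\rho^{(2s-1)n}.
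\]
Letting $n\to\infty$ proves \eqref{amp} for $u$ with $s=1/2$, and for $v$ with any $s>1/2$. Smooth solutions are global by \cite[Theorem 1.3]{Deiga}. We apply Proposition \ref{baire} and intersect the resulting sets over a sequence $s\downarrow1/2$. The norms are continuous in time, so an infinite supremum is an infinite upper limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmOther}]
In each case it suffices to verify \eqref{amp} for one component.

\smallskip
\noindent\textbf{Case A:} $a>1$ and $\gamma\theta>0$. Now $\rho<1$ in \eqref{norm}, and the cascade runs toward low frequencies. The preceding proof gives $|Z(0)|_r\leq K_r$ and $|Z_2(T)|_0^2\gtrsim\rho^{-n}\to\infty$.

\smallskip
\noindent\textbf{Case B:} $1/4<a<1$ and $\gamma\theta>0$. For $n=1$, the system \eqref{HSchain} is
\begin{equation}\label{triad}
DU_0=2\gamma(1-\rho)V_0V_1,\qquad DV_0=-\theta\rho\,U_0V_1,\qquad DV_1=\theta\,U_0V_0 .
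\end{equation}
Since $\rho<0$, the three coefficients have the same sign; this is the explosive case of \cite{KRB}. After multiplying the unknowns by real constants, we may assume that they all equal $1$. Give each unknown the datum $\chi\in C_c^\infty$, where $0\leq\chi\leq1$ and $\chi=1$ on a long interval centered at the origin. The Picard iterates along characteristics increase and are bounded by $(1-t)^{-1}$, so the smooth solution exists for $t<1$. By finite speed of propagation, each unknown equals $(1-t)^{-1}$ for $|x|\leq1$. Letting $T\uparrow1$ gives \eqref{amp} with $s=0$.

\smallskip
\noindent\textbf{Case C:} $a=1$. The resonances are now given by $\xi\xi'\xi''=0$. For $N\geq1$, let $Z_{1,\pm N}=\pm iU$, $Z_{2,\pm N}=V$ and $Z_{2,0}=W$, with $U,V,W$ real and all other modes zero. Then \eqref{res} reduces to
\[
U_t-3N^2U_x=2\gamma NVW,\qquad V_t-3N^2V_x=0,\qquad W_t=2\theta NUV .
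\]
Fix a smooth compactly supported solution for $N=1$ with $U(0)=0$ and $V(0)W(0)\not\equiv0$. Then $U(T)\not\equiv0$ for some small $T$. For general $N$, the triple $(N^rU,V,N^rW)(Nt,x/N)$ is a solution. It satisfies $|Z(0)|_r\lesssim N^{r+1/2}$ and $|Z_1(T/N)|_s\gtrsim N^{s+r+1/2}$. Letting $N\to\infty$ gives \eqref{amp} for every $s>0$.
\end{proof}

\subsection{The Gear--Grimshaw system}

\begin{proof}[Proof of Theorem \ref{thmGG}]
Changing the signs of $u$ and $v$ if necessary, we assume that $g_1<0<g_2$. For $\xi'+\xi''\neq0$, the two mixed resonance conditions are
\begin{align*}
\xi'^3+\xi''^3=\tfrac14(\xi'+\xi'')^3&\iff\xi'=\xi'',\\
\tfrac14(\xi'^3+\xi''^3)=(\xi'+\xi'')^3&\iff\xi'^2+3\xi'\xi''+\xi''^2=0\iff\xi''/\xi'=-\sigma^{\pm2}.
\end{align*}
Write $u[\xi]$ and $v[\xi]$ for the modes with frequencies $\pm\xi$. Since $\sigma+\sigma^2=1$, the resonant triads are
\begin{equation}\label{triads}
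\big(v[\xi],\,v[\xi],\,u[2\xi]\big)\qquad\text{and}\qquad\big(u[\xi],\,v[\sigma\xi],\,u[\sigma^2\xi]\big),\qquad\xi>0 .
\end{equation}
Let $\xi_j=(2\sigma)^j$. We use the modes
\begin{equation}\label{modes}
z_{1,\xi_j}=\sigma^{j/2}C_j,\qquad z_{2,\sigma\xi_j}=\sigma^{(j+1)/2}B_j,\qquad z_{1,\sigma^2\xi_j}=\sigma^{(j+2)/2}A_j,
\end{equation}
with $0\leq j\leq n$ for the first and $0\leq j<n$ for the other two.

We check that no other mode is excited. If two members of a triad of the first kind are present, then one of them is some $v[\sigma\xi_j]$. The triad is then $(B_j,B_j,C_{j+1})$. For the second kind, note that $\sigma$ is an algebraic unit, so $2$ and $\sigma$ are multiplicatively independent. We may thus assign the index $q-p$ to the frequency $2^p\sigma^q$. In \eqref{modes}, the modes of $u$ have index $0$ or $2$, and those of $v$ have index $1$. A triad of the second kind has indices $(d,d+1,d+2)$. If two of its members are present, then $d=0$, and the triad is $(C_j,B_j,A_j)$ for some $j<n$.

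Consequently, \eqref{real} reduces to
\begin{align*}
Dz_{1,\xi_j}&=2g_1\xi_j\,z_{1,\sigma^2\xi_j}\,z_{2,\sigma\xi_j}+g_2\xi_j\,z_{2,\sigma\xi_{j-1}}^2,\\
Dz_{2,\sigma\xi_j}&=-2g_1\sigma\xi_j\,z_{1,\xi_j}\,z_{1,\sigma^2\xi_j}-g_2\xi_{j+1}\,z_{1,\xi_{j+1}}\,z_{2,\sigma\xi_j},\\
Dz_{1,\sigma^2\xi_j}&=-2g_1\sigma^2\xi_j\,z_{1,\xi_j}\,z_{2,\sigma\xi_j}.
\end{align*}
In the variables \eqref{modes}, this is \eqref{II} with
\[
\lambda_j=-2g_1\xi_j\sigma^{(j+3)/2},\qquad\kappa_j=g_2\xi_{j+1}\sigma^{(j+1)/2}.
\]
In the coordinate $y=-x$, the velocities are
\[
c(A_j)=\tfrac34\sigma^4\xi_j^2,\qquad c(C_j)=\tfrac34\xi_j^2,\qquad c(B_j)=3\sigma^2\xi_j^2=\tfrac34\xi_{j+1}^2,
\]
so \eqref{vel} holds.

Fix $r$. Given $n$, apply Proposition \ref{cascade} with $\delta$ so small that $|Z(0)|_r\leq K_r$, with $K_r$ independent of $n$. By \eqref{sstar}, $\sigma(2\sigma)^{2s_*}=1$. Hence
\[
|Z_1(T)|_{s_*}^2\gtrsim\sum_{j<n}\xi_j^{2s_*}\sigma^j\|A_j(T)\|^2\geq\frac n2 .
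\]
This proves \eqref{amp} for $u$ with $s=s_*$. Smooth solutions of \eqref{GG} are global and bounded in $\HH^1$, so Proposition \ref{baire} completes the proof.
\end{proof}

\subsection{Polynomial growth off the diagonal}

\begin{proof}[Proof of Theorem \ref{thmRate}]
By \eqref{region}, $0<s<k$. Fix $0<\alpha<(k-s)/(2s)$. Let $\mathscr F_m$ be the set of data in $H^k\times H^s$ such that $\|u(t)\|_{H^k}\leq m\langle t\rangle^\alpha$ for all $t\geq0$. It is closed, by the global well-posedness in \cite[Theorem 1.3]{Deiga}. It suffices to show that it has empty interior, since we can then apply Baire's theorem to a sequence of exponents $\alpha$.

Take a smooth compactly supported solution of \eqref{triad} with $U_0(0)=0$ and $V_0(0)=V_1(0)\not\equiv0$. For small $T$ it exists on $[0,T]$ and $U_0(T)\not\equiv0$. The solutions given by Lemma \ref{wkb} satisfy
\[
w_1^\epsilon(0)=0,\qquad\|w_2^\epsilon(0)\|_{H^s}\lesssim\epsilon^{1/2},\qquad\|w_1^\epsilon(T/\epsilon)\|_{\dot H^k}\gtrsim\epsilon^{1/2}.
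\]
Given $\delta>0$ and a large $N$, let $\epsilon=\delta^2N^{-2s-3}$ and $\bw(t,x)=N^2\bw^\epsilon(N^3t,Nx)$. This is again a solution of \eqref{HS}, and
\[
\|\bw(0)\|_{H^k\times H^s}\lesssim\delta,\qquad\|w_1(t_N)\|_{H^k}\gtrsim\delta N^{k-s},\qquad\text{where }t_N=T\delta^{-2}N^{2s}.
\]
Since $2s\alpha<k-s$, we have $\|w_1(t_N)\|_{H^k}>m\langle t_N\rangle^\alpha$ for large $N$. By Lemma \ref{super}, adding a distant translate of $\bw(0)$ to any datum in $\HH^\infty$ produces a datum outside $\mathscr F_m$. As $\delta$ is arbitrary and $\HH^\infty$ is dense in $H^k\times H^s$, the set $\mathscr F_m$ has empty interior.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} B. Alvarez-Samaniego and X. Carvajal, \emph{On the local well-posedness for some systems of coupled KdV equations}, Nonlinear Anal. 69 (2008), 692--715.

\bibitem{ABDP} J. A. Armstrong, N. Bloembergen, J. Ducuing and P. S. Pershan, \emph{Interactions between light waves in a nonlinear dielectric}, Phys. Rev. 127 (1962), 1918--1939.

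\bibitem{BPST} J. L. Bona, G. Ponce, J.-C. Saut and M. M. Tom, \emph{A model system for strong interaction between internal solitary waves}, Comm. Math. Phys. 143 (1992), 287--313.

\bibitem{B96} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996), 277--304.

\bibitem{B00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.

\bibitem{ChenT} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{ChenR} X. Chen, \emph{Infinite cascades for the cubic nonlinear half-wave equation on the line}, arXiv:2609.27813.

\bibitem{ChenNLS} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

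\bibitem{Deiga} R. Deiga, \emph{Sharp local well-posedness for the Hirota--Satsuma system}, arXiv:2605.06503.

\bibitem{Feng} X. Feng, \emph{Global well-posedness of the initial value problem for the Hirota--Satsuma system}, Manuscripta Math. 84 (1994), 361--378.

\bibitem{GG} J. A. Gear and R. Grimshaw, \emph{Weak and strong interactions between internal solitary waves}, Stud. Appl. Math. 70 (1984), 235--258.

\bibitem{GerardGrellier} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GL} P. G\'erard and E. Lenzmann, \emph{The Calogero--Moser derivative nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 77 (2024), 4008--4062.

\bibitem{GP} P. G\'erard and A. Pushnitski, \emph{Unbounded Hankel operators and the flow of the cubic Szeg\H o equation on the line}, Invent. Math. 232 (2023), 995--1026.

\bibitem{Hani} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.

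\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.

\bibitem{HO} N. Hayashi and T. Ozawa, \emph{Remarks on nonlinear Schr\"odinger equations in one space dimension}, Differential Integral Equations 7 (1994), 453--461.

\bibitem{HS} R. Hirota and J. Satsuma, \emph{Soliton solutions of a coupled Korteweg--de Vries equation}, Phys. Lett. A 85 (1981), 407--408.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Resonant one dimensional nonlinear geometric optics}, J. Funct. Anal. 114 (1993), 106--231.

\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983), 93--128.

\bibitem{KRB} D. J. Kaup, A. Reiman and A. Bers, \emph{Space-time evolution of nonlinear three-wave interactions. I. Interaction in a homogeneous medium}, Rev. Mod. Phys. 51 (1979), 275--309.

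\bibitem{MSF} V. M. Malkin, G. Shvets and N. J. Fisch, \emph{Fast compression of laser beams to highly overcritical powers}, Phys. Rev. Lett. 82 (1999), 4448--4451.

\bibitem{Staffilani} G. Staffilani, \emph{On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations}, Duke Math. J. 86 (1997), 109--142.

\bibitem{YZ} X. Yang and B.-Y. Zhang, \emph{Local well-posedness of the coupled KdV-KdV systems on $\R$}, arXiv:1812.08261.

\end{thebibliography}

\end{document}
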